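\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Example}{Example}
\newtheorem{Definition}{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\begin{center}
{\Large\bf Lifted sum patterns and mutually orthogonal Latin squares}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract:}
Sum patterns, a variant of strong difference families, are lifted to a plane over a finite field and used to add points to transversal designs. It follows that for every $\varepsilon>0$ and every sufficiently large $n$ there are at least $n^{9/29-\varepsilon}$ mutually orthogonal Latin squares of order $n$. The exponent $9/29$ exceeds $0.31$, whereas the exponents in the literature are below $0.07$. Under the Riemann hypothesis it can be replaced by $1/3$.

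\section{Introduction}

We write $[k]=\{1,\dots,k\}$, always with $k\ge3$, and $\F_q$ for the field with $q$ elements. A \emph{block} on a set $X$ is a subset of $X\times[k]$ with one element in each group $X\times\{i\}$. A \emph{transversal design} TD$(k,n)$ is a family of blocks on an $n$-set that covers every pair of elements from different groups exactly once. It is equivalent to $k-2$ mutually orthogonal Latin squares of order $n$. The largest number of such squares is denoted by $N(n)$.

If $p\ge k$ is a prime power and $c_1,\dots,c_k\in\F_p$ are distinct, the blocks $\{(x+c_iy,i):i\in[k]\}$, for $x,y\in\F_p$, form a TD$(k,p)$. It contains all the \emph{diagonal} blocks $\{x\}\times[k]$. Its other blocks form what we call the \emph{standard design} on a $p$-set. This covers exactly the pairs $\{(x,i),(y,j)\}$ with $x\ne y$ and $i\ne j$.

The growth of $N(n)$ for general $n$ is a long-standing problem. Chowla, Erd\H{o}s and Straus \cite{ces} proved $N(n)\gg n^{1/91}$, and Rogers \cite{ro} obtained every exponent below $1/42$. Wilson \cite{w} reached $1/17$ with a new construction. Better sieve estimates then gave $1/14.8$ (Beth \cite{be}) and $10/143$ (Lu \cite{lu}). For recent progress on individual small orders, see \cite{rosin}. Our main result is the following.

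\begin{Theorem}\label{main}
For every $\varepsilon>0$ and all sufficiently large $n$, we have $N(n)\ge n^{9/29-\varepsilon}$. If the Riemann hypothesis holds, then $N(n)\ge n^{1/3-\varepsilon}$ for all sufficiently large $n$.
\end{Theorem}

The starting point is the method of strong difference families, due to Buratti \cite{bu}, in the form developed by Chang, Costa, Feng and Wang \cite{ccfw}. There a small pattern with repeated differences is lifted so that the repetitions fall into distinct cyclotomic classes. Multipliers then turn the lift into a design of index one. We use the classes of $\F_q^*$ in $\F_{q^2}^*$, that is, the directions of a plane. The direction of a chord of a conic depends only on the sum of the parameters of its ends. The cyclotomic conditions can therefore be solved explicitly, in a very small field, by means of the following object.

\begin{Definition}
A $(v,k,\sigma)$ \emph{sum pattern} is a list of words $(x;e_1,\dots,e_k)$ over $\Z_v$, in each of which at most one $e_l$ is replaced by a blank $*$, such that
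\begin{itemize}
\item[$1)$] for each $l\in[k]$, exactly $\sigma$ words are blank at $l$;
\item[$2)$] for $i\ne j$, the sums $x+e_i+e_j$, taken over the words that are blank at neither $i$ nor $j$, cover $\Z_v$ exactly once.
\end{itemize}
\end{Definition}

\begin{Example}
The words $(1;*,0,0,0)$, $(0;1,*,0,0)$, $(1;1,1,*,0)$ and $(0;1,1,1,*)$ form a $(2,4,1)$ sum pattern.
\end{Example}

After lifting, the blanks are filled with extra points, as in a quasi-difference matrix \cite{w2}. From now on $q$ is an odd prime, $V=\F_q^2$, and $E$ is a set of extra points.

\begin{Definition}
Let $S_z\subseteq V$ be given for each $z\in E$, together with some pairwise disjoint subsets of $E$, called \emph{cells}. An \emph{attachment} with these data is a family of blocks on $V\cup E$ that covers the pair $\{(x,i),(y,j)\}$, $i\ne j$, exactly once in each of the following cases, and covers no other pair:
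\[
x,y\in V;\qquad x\in E\text{ and }y\in S_x;\qquad x,y\text{ are distinct points of one cell}.
\]
\end{Definition}

Attachments are assembled by a variant of the constructions of Wilson \cite{w} and of Brouwer and van Rees \cite{bv}. Let $t$ be a prime and let $\tau_1,\dots,\tau_k\in\F_t$ be distinct. Call the elements of $\F_t^2$ \emph{sites}, and put $\pi_i(x,y)=x+\tau_iy$.

\begin{Proposition}\label{basic}
Suppose that every site $\beta$ carries an attachment, with sets $S_z(\beta)$. Suppose also that some subsets of $E$, called \emph{cliques}, are given, whose sizes are prime powers not less than $k$. Assume that
\begin{itemize}
\item[$1)$] for all $z\in E$, $i\in[k]$ and $x\in\F_t$, the nonempty sets $S_z(\beta)$ with $\pi_i(\beta)=x$ partition $V$;
\item[$2)$] the cliques and the cells of all sites together cover each pair of points of $E$ exactly once.
\end{itemize}
Then there is a {\rm TD}$(k,q^2t+|E|)$.
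\end{Proposition}

\begin{proof}
We construct blocks on $(V\times\F_t)\cup E$. In the attachment at $\beta$, replace $(v,i)$ by $((v,\pi_i(\beta)),i)$ for each $v\in V$. Add a standard design on each clique and the diagonal blocks on $E$. For $i\ne j$ the map $(\pi_i,\pi_j)$ is a bijection of $\F_t^2$, so pairs with no extra point are covered once. Condition 1) deals with pairs having one extra point. Condition 2) and the diagonal blocks deal with the remaining pairs.
\end{proof}

In Section 2 we obtain attachments from two lifts of a sum pattern. Section 3 provides the numerical parameters and a packing lemma, and Section 4 proves Theorem \ref{main}. Two applications appear in Section 5 and some questions in Section 6.

We use the following four known results. Say that $\vartheta\in[0,1/2)$ is a \emph{short interval exponent} if the following holds for every sufficiently small $\delta>0$ and every $A>0$. For all but $O(X/\log^AX)$ positive integers $x\le X$, the interval $[x,x+x^{\vartheta+\delta}]$ contains $\gg x^{\vartheta+\delta}/\log x$ primes.

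\begin{Theorem}[Jia \cite{jia}; Selberg \cite{se}]\label{short}
The number $1/20$ is a short interval exponent. Under the Riemann hypothesis, so is $0$.
\end{Theorem}

\begin{Theorem}[Maynard \cite{may}]\label{maynard}
There is a constant $K\ge3$ with the following property. If the distinct nonnegative integers $h_1,\dots,h_K$ miss a residue class modulo every prime, then for large $X$ there are $\gg X/\log^KX$ integers $x\in[X,2X]$ for which at least three of the numbers $x+h_i$ are prime.
\end{Theorem}

\begin{Theorem}[Vinogradov's theorem in progressions \cite{ay}]\label{vino}
Fix $M\ge1$. Every large $x\equiv3\pmod{2M}$ has $\gg x^2/\log^3x$ representations as a sum of three primes congruent to $1$ modulo $2M$.
\end{Theorem}

\begin{Theorem}[Barber, K\"uhn, Lo and Osthus \cite{bklo}]\label{dense}
For each $g\ge3$ there is $\eta>0$ such that the following holds for large $v$. A graph on $v$ vertices with minimum degree at least $(1-\eta)v$ decomposes into copies of $K_g$, provided that $g-1$ divides all its degrees and $\binom g2$ divides its number of edges.
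\end{Theorem}

\section{Lifts of sum patterns}

We first give a family of sum patterns, and then lift it additively and multiplicatively.

\begin{Lemma}\label{pattern}
If $0\le\sigma(k-2)\le v$, the following words form a $(v,k,\sigma)$ sum pattern:
\begin{align*}
&(s(k-2)+l;\ \underbrace{-1,\dots,-1}_{l-1},*,0,\dots,0)&&(0\le s<\sigma,\ l\in[k]),\\
&(x;\ 0,\dots,0)&&(\sigma(k-2)<x\le v).
\end{align*}
\end{Lemma}

\begin{proof}
Fix $i<j$ and $s$. The word that is blank at $l$ gives the sum $s(k-2)+l'$, where $l'=l$ if $l<i$, $l'=l-1$ if $i<l<j$, and $l'=l-2$ if $l>j$. Thus $l'$ runs once through $[k-2]$. The words without a blank give the remaining sums.
\end{proof}

\begin{Proposition}\label{add}
Let $k\le q+1$ and $\sigma(k-2)\le q$, and let $Z\subseteq E$ have $\sigma q$ points. There is an attachment without cells in which $S_z=V$ for $z\in Z$ and $S_z=\emptyset$ otherwise.
\end{Proposition}

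\begin{proof}
Identify $V$ with $\F_{q^2}$. Choose $\theta\ne0$ with $\theta^q=-\theta$, and distinct $\zeta_1,\dots,\zeta_k$ with $\zeta_i^{q+1}=1$. For each word of a $(q,k,\sigma)$ sum pattern and each $y\in\F_q$, put $P_i=(y+\theta(x/2+e_i))\zeta_i$ at the positions that are not blank. Then
\[
\frac{P_i-P_j}{\zeta_i-\zeta_j}=y+\frac{e_i-e_j}{2}\cdot\theta\,\frac{\zeta_i+\zeta_j}{\zeta_i-\zeta_j}+\theta\,\frac{x+e_i+e_j}{2}.
\]
The middle term is fixed by the $q$th power map, so it lies in $\F_q$. Hence the differences $P_i-P_j$ cover $V$ once. The translates $\{(P_i+v,i)\}_i$, for $v\in V$, therefore cover every pair from different groups of $V\times[k]$ once.

Exactly $\sigma q$ tuples $(P_i)$ are blank at $l$. The translates of each one partition $V\times([k]\setminus\{l\})$. Match these tuples with the points $z\in Z$, and add $(z,l)$ to the corresponding translates.
\end{proof}

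The multiplicative lift can also join an extra point to the complement of a line. Call a direction of $V$ \emph{free} unless its slope is a nonzero square. A \emph{full team} is a set of $q-1$ extra points, each assigned the set $V$. For a direction $L$, an \emph{$L$-team} is a set of $q$ extra points, assigned bijectively the complements of the $q$ lines of direction $L$.

\begin{Proposition}\label{mult}
Let $k<(q-1)/2$. Take $\sigma$ disjoint teams of any kinds, where $\sigma(k-2)\le(q-1)/2$. For the lines $\ell$ of free directions, take pairwise disjoint, possibly empty, sets $G_\ell\subseteq E$ with $q+|G_\ell|$ prime. Assume that every point of $G_\ell$ that belongs to a team is assigned $V\setminus\ell$.

Then there is an attachment whose cells are the nonempty sets $G_\ell$. In it, $S_z$ is the union of the set assigned to $z$, if there is one, and the line $\ell$ with $z\in G_\ell$, if there is one.
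\end{Proposition}

\begin{proof}
Let $\omega$ generate the nonzero squares of $\F_q$, and use Lemma \ref{pattern} with $v=(q-1)/2$. In each word the numbers $i+e_i$ are distinct modulo $v$. Put
\[
P_i=\bigl(\omega^{-i-e_i},\,-\omega^{x+i+e_i}\bigr).
\]
The vector $P_i-P_j$ has slope $\omega^{i+j}\omega^{x+e_i+e_j}$, which runs once through the nonzero squares as the word varies. So the sets
\[
B(\mu,u)=\{(\mu P_i+u,i)\}_i\qquad(\mu\in\F_q^*,\ u\in V),
\]
taken over all words, cover once the pairs $\{(u,i),(u',j)\}$ for which $u\ne u'$ and the direction of $u-u'$ is not free. Add the diagonal blocks on $V$, and a standard design on $\ell\cup G_\ell$ for every line $\ell$ of a free direction.

For each $l$, match the $\sigma$ words that are blank at $l$ with the teams. Consider one such word. If its team is full, split its sets $B(\mu,u)$ into $q-1$ classes according to $\mu$. Each class partitions $V\times([k]\setminus\{l\})$.

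If its team is an $L$-team, choose $o\in V$ such that the line of direction $L$ through $o$ contains no $P_i$. This is possible because $k<q$. Split the sets $B(\mu,u)$ according to the line $\ell$ of direction $L$ that contains $\mu o+u$. Since
\[
\mu P_i+u=\mu(P_i-o)+(\mu o+u),
\]
the class of $\ell$ partitions $(V\setminus\ell)\times([k]\setminus\{l\})$.

In both cases the classes correspond to the points $z$ of the team. Add $(z,l)$ to every set in the class of $z$.
\end{proof}

\section{Parameters and a packing lemma}

Fix a short interval exponent $\vartheta$ and a small $\delta>0$ with $\vartheta+3\delta<1/2$. Define $T$ and $\lambda$ by
\[
n=T^{3-2\vartheta-6\delta},\qquad\lambda=\log T.
\]
Asymptotic notation refers to $n\to\infty$, and implied constants may depend on $\vartheta$ and $\delta$.

\begin{Lemma}\label{param}
For every large $n$ there are primes $q,t,a,b,m$, integers $0\le c\le w$, and bounded even integers $4\le g<g'$ with $\gcd(g-1,g'-1)=1$, such that
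\begin{itemize}
\item[$1)$] $n=q^2t+ab+w$, and the numbers $q+g$, $q+g'$ and $a+w-c$ are prime;
\item[$2)$] $q\asymp T^{1-\vartheta-3\delta}$, $t\asymp T$, $a\asymp q\lambda$ and $ab\sim\rho qt$, where $\rho=(g+g')/2-1$;
\item[$3)$] $m\mid t-1$, $\lambda^2\le m\le T^\delta$, $w=O(b/\lambda)$ and $c=O(T^{\vartheta+\delta})$.
\end{itemize}
\end{Lemma}

\begin{proof}
Choose positive multiples $h_1<\dots<h_K$ of $K!$ in turn. Every prime dividing some $h_j-h_i-1$ with $i<j<l$ exceeds $K$. So we may require $h_l$ to differ from all of $h_1,\dots,h_{l-1}$ modulo each such prime. Then $\gcd(h_j-h_i-1,h_l-h_i-1)=1$ whenever $i<j<l$.

Put $Q=T^{1-\vartheta-3\delta}$ and $H=T/Q$. By Theorem \ref{maynard} and the pigeonhole principle, there is a pair $g=h_j-h_i$, $g'=h_l-h_i$ such that $q,q+g,q+g'$ are all prime for $\gg Q/\lambda^K$ values of $q\in[Q,3Q]$.

For these $q$, the numbers $x_q=n/(q^2+\rho q)\asymp T$ are $\gg H$ apart. The intervals $[x_q,x_q+H/\lambda]$ thus contain $\gg T/\lambda^{K+1}$ integers in all. One of these integers starts an interval of length $Y\asymp T^{\vartheta+\delta}$ containing $\gg Y/\lambda$ primes. Fix the corresponding $q$.

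By the upper bound sieve \cite[Theorem 2.2]{hr}, only $O(Y(\log\lambda)^2/\lambda^2)$ integers $t$ in this interval have $t(t-1)$ free of prime factors in $[\lambda^2,T^{\delta/3}]$. We can therefore choose $t$ and $m$. Since $t=x_q+O(H/\lambda)$, the number $R=n-q^2t$ satisfies $R\sim\rho qt$.

For the $\gg q$ primes $a\in[q\lambda,2q\lambda]$, the intervals $[R/a-H/\lambda^3,R/a]$ are disjoint and have total length $\gg T/\lambda^3$. Apply the definition of $\vartheta$ to the integers in their left halves. Double counting shows that the intervals contain $\gg T/\lambda^4$ primes $b$. Each resulting pair $(a,b)$ gives $w=R-ab$ with $0\le w\ll T/\lambda^2\asymp b/\lambda$.

A given value $v=a+w$ arises from only $O(1)$ pairs, because the prime $a>T^{1/2}$ divides $R-v=a(b-1)=O(T^2)$. So we obtain $\gg T/\lambda^4$ distinct values $v\le T$. All but $O(T/\lambda^5)$ positive integers $v\le T$ satisfy $v\ge2a$ and have a prime in $[v-\lceil T^{\vartheta+\delta}\rceil,v]$. Choose a pair $(a,b)$ with such a value, and write that prime as $v-c$. Then $c<a\le w$.
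\end{proof}

\begin{Lemma}\label{sums}
Fix an even integer $M$. For every large integer $x$ and every integer $r$ there are prime powers $p_1,\dots,p_s\ge x/\log^4x$ with
\[
\sum_j(p_j-1)=x,\qquad\sum_j\binom{p_j}2\equiv r\pmod M.
\]
\end{Lemma}

\begin{proof}
The element $f(p)=(p-1,\binom p2)$ of $\Z_{2M}\times\Z_M$ depends only on $p$ modulo $2M$. Consider the reduced residue classes modulo $2M$, one class containing infinitely many powers of $2$, and one containing infinitely many powers of $3$. Each contains a prime power within a bounded factor of any large number.

The values of $f$ on these classes generate $\Z_{2M}\times\Z_M$. It suffices to check this modulo each prime $\ell\mid M$. The class $-1$ gives $(-2,1)$. If $\ell\le3$, the powers of $\ell$ give $(-1,0)$. If $\ell\ge5$, a reduced class congruent to $2$ modulo $\ell$ gives $(1,1)$. In each case the two vectors are independent.

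Hence a bounded number of prime powers of size $\asymp x$, with sum at most $x/2$, have $f$-values adding up to $(x,r)$. The remainder $x'=x-\sum(p_j-1)\ge x/2$ is divisible by $2M$. Apply Theorem \ref{vino} to $x'+3$. Only $O(x^2/\log^4x)$ of the representations use a prime below $x/\log^4x$, and primes congruent to $1$ modulo $2M$ have $f(p)=0$.
\end{proof}

The last lemma is an exchange argument in the style of Sauer and Spencer \cite{ss}. Suppose that $v$ objects are to be put into $v$ places, and that the places are grouped into boxes. Certain objects are forbidden in certain boxes, and certain pairs of objects clash. A partial placement is \emph{legal} if no box holds a forbidden object or two clashing objects. A box \emph{rejects} an object that is forbidden in it or clashes with one of its present occupants.

\begin{Lemma}\label{swap}
Suppose that, under every legal partial placement, each box rejects fewer than $v/2$ objects, and the boxes rejecting any one object have fewer than $v/2$ places in total. Then all the objects can be placed legally.
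\end{Lemma}

\begin{proof}
Take a largest legal partial placement, and suppose that an object $x$ is unplaced and a box $B$ has an empty place. Extend the placement arbitrarily to a bijection. By the two bounds, some object $x'$ is not rejected by $B$ and corresponds to a place in a box $B'$ that does not reject $x$. By maximality $B'$ is full, so $B'\ne B$ and $x'$ is already placed. Moving $x'$ to $B$ and putting $x$ into $B'$ gives a larger legal placement, a contradiction.
\end{proof}

\section{Transversal designs of every large order}

Take the parameters of Lemma \ref{param}, and put
\[
k=\Bigl\lfloor\frac{q^2}{t\lambda}\Bigr\rfloor,\qquad\Delta=g'-g,\qquad M=g(g-1)g'\Delta.
\]
We have $b\asymp t/\lambda$, and we shall often use the estimates
\begin{equation}\label{est}
w,\ \ t/m,\ \ m(c+1)q\lambda\ =\ o(b),\qquad(c+1)k\lambda^4=o(q),\qquad b=o(q^2).
\end{equation}
In particular, Lemma \ref{sums} with $x\asymp q$ produces prime powers larger than $k$.

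\begin{Theorem}\label{TD}
For every sufficiently large $n$ there is a {\rm TD}$(k,n)$.
\end{Theorem}

Here is the plan. The set $E$ consists of the points of a TD$(a,b)$ and a set $C$ of $w$ further points. The blocks of the TD$(a,b)$ are used as cliques. What remains are the pairs inside its groups and the pairs meeting $C$, and nearly all of these will be covered by cells of sizes $g$ and $g'$.

Each group is attached along one of $q$ rows of sites. A point of $C$ is attached to a different line of $V$ on each of these rows, so it can share cells with every group. The other devices in the proof make the counts exact.

\begin{proof}
We verify the conditions of Proposition \ref{basic}. Two points of $E$ are called \emph{joined} once they lie in a common clique or cell. No pair will be joined twice.

\medskip\noindent{\bf Step 1. Rows, columns and arms.}
Choose $\tau_1,\dots,\tau_k$ in the subgroup of index $m$ of $\F_t^*$. Let $K_1,\dots,K_m$ be its cosets, with $0$ added to $K_1$. A \emph{row} is a set $\F_t\times\{y\}$, and a \emph{column} is a set $\{x\}\times\F_t$.

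The row and the column through a site $o$ are divided into the \emph{arms} $o+(K_s\times\{0\})$ and $o+(\{0\}\times K_s)$, for $s\in[m]$. Since $\tau_iK_s=K_s$,
\begin{equation}\label{arms}
\pi_i\text{ maps both $s$th arms at $o$ bijectively onto }\pi_i(o)+K_s.
\end{equation}
This observation underlies Megyesi's examples of sets that determine few directions \cite{re}.

Let $U=K_2\cup\dots\cup K_{\lceil m/2\rceil}$ and
\[
\mathcal Z=((\F_t\setminus U)\times\{0\})\cup(\{0\}\times U).
\]
Each $\pi_i$ maps $\mathcal Z$ bijectively onto $\F_t$. At least $t/3$ rows and $t/3$ columns miss $\mathcal Z$. Choose $q$ of these rows and index them by $r\in\F_q$. We shall also choose $o(t)$ distinct columns, all missing $\mathcal Z$.

\medskip\noindent{\bf Step 2. Parts and the first cliques.}
Since $a\le b$, there is a TD$(a,b)$. Call its groups \emph{parts}. Let $E$ consist of its $ab$ points and a set $C=C_1\cup C_2$, where $|C_1|=w-c$ and $|C_2|=c$.

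Distribute the parts as evenly as possible among the $q$ rows. Row $r$ receives $h_r\asymp\lambda$ parts, with union $H_r$, and $h_rb\sim\rho t$. Call one part in each row \emph{principal}. Fix a block $B_0$ of the TD$(a,b)$, and let $z_P$ be its point in the part $P$. Take $B_0\cup C_1$ and all the other blocks as cliques.

Split $C_1$ into sets of size $q$ and at most one smaller set, and split $C_2$ into singletons. Index the resulting sets $C_L$ by distinct free directions $L$. Their number $D$ is $o(b/q)$.

Label the points of each $C_L$ injectively by elements of $\F_q$. The \emph{home row} of a point of $C$ is the row indexed by its label, so each row is the home of at most $D$ points. The total number of unused labels is $u=qD-w\le(c+1)q$.

From now on, \emph{fresh} points are points of a part, outside $B_0$, that have not been selected before. Let $p\in[k,2k]$ be prime. For each pair $\{y,y'\}\subseteq B_0\cup C$ that meets $C_2$, written with $y\in C_2$, make a clique from $y$, $y'$ and $p-2$ fresh points. If $y'=z_P$, take these points from $P$. If $y'\in C$, take them from the principal part of the home row of $y'$.

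Every pair that is still unjoined lies inside a part, or has one point in $C$ and the other in some $P\setminus\{z_P\}$. With one exception stated in Step 5, only $o(b)$ fresh points will ever be taken from a part. Indeed, by \eqref{est} their number is $O(Dq+m(u+q)+q\lambda)=o(b)$.

\medskip\noindent{\bf Step 3. Units and guest slots.}
Let $o$ be the site where a column meets row $r$. A \emph{unit} at $o$ consists of $m$ fresh points $z_1,\dots,z_m$ of the principal part of row $r$. We say that $z_s$ is \emph{away} on the $s$th row arm at $o$ and is \emph{carried} on the $s$th column arm at $o$. So exactly one point of the unit is away at each site of the row, and exactly one is carried at each site of the column. We use two kinds of columns.

An \emph{ordinary column} has exactly $q-1$ units. For each row $r$, choose $\Delta$ ordinary columns with all their units on row $r$, and call them the \emph{private columns} of $r$. More ordinary columns will be added in Step 5.

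For each $L$ and each label $x$ not used in $C_L$, choose a \emph{substitute column} with one unit on each of the $q$ rows. The points of these units are called \emph{substitutes}.

Number the lines of direction $L$ as $\ell(L,x)$, for $x\in\F_q$. At each site $\beta$ of row $r$, create a \emph{guest slot} for each of the $D$ directions $L$ and each $x\in\F_q$. Its line is $\ell(L,x+r)$. Its \emph{guest} is the point of $C_L$ labelled $x$, if there is one. Otherwise its guest is the point that is away at $\beta$ in the unit on row $r$ of the corresponding substitute column.

The slot will become a cell of size $\gamma(\beta,L)\in\{g,g'\}$. Thus it has $\gamma(\beta,L)-1$ \emph{vacancies}.

\medskip\noindent{\bf Step 4. Sizes of the guest slots.}
Put $f_y=c(p-2)$ for $y\in C_1$ and $f_y=0$ for $y\in C_2$. There are numbers $d(r,L)\sim\rho t$ with the following property. For every $y\in C_L$, the number of points of $H_r$ not joined to $y$ is $d(r,L)-f_y$ if $r$ is the home row of $y$, and is $d(r,L)$ otherwise. Indeed, $d(r,L)=h_r(b-1)$ works when $C_L\subseteq C_1$. Each other $C_L$ is a single point, joined so far to $o(t)$ points of $H_r$.

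As $\gcd(g-1,\Delta)=1$, we can choose $\varphi(r,L)\in[\Delta]$ so that
\[
s(r,L):=d(r,L)-(g-1)\varphi(r,L)\equiv(g-1)t\pmod\Delta.
\]
Then $s(r,L)=(g-1)t+j\Delta$ with $j\sim t/2$. Put $\gamma(\beta,L)=g'$ at $j$ sites of row $r$ lying on no private column, and $\gamma(\beta,L)=g$ at its other sites. Each $y\in C_L$ now has $s(r,L)$ vacancies on row $r$.

Let $\Phi_L=(g-1)\sum_r\varphi(r,L)$. We have $\Phi_L\asymp q$ and $f_y=o(q)$. For each $y\in C_L$ do the following.
\begin{itemize}
\item[(a)] Using Lemma \ref{sums}, join $y$ to exactly $\Phi_L-f_y$ fresh points of the principal part of its home row, by cliques that meet only in $y$.
\item[(b)] For every $r$, take $\varphi(r,L)$ private columns of $r$. At the site where such a column meets the home row of $y$, fill the slot of $y$ with $g-1$ of the $q-1$ points carried there.
\end{itemize}
The points chosen in (b) must be mutually unjoined and lie in no other cell at that site. The second requirement excludes at most $gD=o(q)$ points. Each $y$ uses a column at most once, so only $O(w)=o(q^2)$ pairs of candidates are joined. Tur\'an's theorem therefore provides the $g-1$ points. None of them was joined to $y$ before, since units are disjoint and consist of fresh points.

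On the home row of $y$, the number of points not joined to $y$ and the number of its remaining vacancies now both equal $s(r,L)-\Phi_L$. On every other row they both equal $s(r,L)$.

Next distribute the unfilled slots of $y$ on row $r$ among the parts of that row. We do this so that each part $P$ receives exactly as many vacancies as it has points not joined to $y$. To see that this is possible, note that each of these demands is $\sim b$, and that there are $\sim t/2$ slots of each size. Since $\gcd(g-1,g'-1)=1$, the demand of a nonprincipal part can be met exactly with numbers of slots within $O(1)$ of its proportional shares. The principal part is left with numbers within $O(\lambda)$ of its shares. These are positive and meet its demand exactly.

Give all slots whose guests are substitutes to the principal part of their row.

\medskip\noindent{\bf Step 5. Congruences.}
Put $s_r=\sum_Ls(r,L)$, and choose integers $\nu_r^0$ with $t\nu_r^0\equiv s_r\pmod M$. Choose $0\le\sigma<M$ with
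\begin{equation}\label{sig}
ab-\sigma q-qu-\sum_r\nu_r^0\equiv0\pmod M.
\end{equation}
Let $Z$ consist of $\sigma q$ points $z_P$ of nonprincipal parts.

For a part $P$, let $e_P$ be the number of pairs in $P$ that will still be unjoined after its guest slots have been filled from $P$. This number does not depend on how they are filled. We adjust it by adding cliques inside $P$.

If $z_P\notin Z$, join $z_P$ to $q$ fresh points of $P$ by cliques meeting only in $z_P$. If $z_P\in Z$, split \emph{all} the fresh points of $P$ into sets with sizes in $[q,2q]$, and treat each set in this way. This is the exception mentioned in Step 2, and it leaves $z_P$ joined to every other point of $E$. In both cases Lemma \ref{sums} lets us make $e_P\equiv0\pmod M$.

For the primes $p'\equiv1\pmod{2M}$ in $(q/2,q)$, the numbers $\binom{p'}2$ take $\gg q/\lambda$ values modulo $q$. By the Cauchy--Davenport theorem, every residue modulo $q$ is a sum of $O(\lambda)$ of them. So we can add disjoint cliques of such sizes, on fresh points of the principal part of row $r$, to obtain
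\[
e_r:=\sum_{P\subseteq H_r}e_P\equiv0\pmod{qM}.
\]
This completes the list of cliques. So far each point of $P\setminus Z$ is joined to $O(q)$ points of $P$. The guest slots of $P$ will join $O(wb+ut)=o(b^2)$ pairs. Hence $e_P\sim b^2/2$ and $e_r\asymp tb$.

For an integer $\nu_r\equiv\nu_r^0\pmod M$, the numbers
\[
A_r=\frac{(g'-1)(t\nu_r-s_r)-2e_r/q}{g\Delta},\qquad
A'_r=\frac{2e_r/q-(g-1)(t\nu_r-s_r)}{g'\Delta}
\]
are integers, and they satisfy
\begin{equation}\label{AA}
gA_r+g'A'_r=t\nu_r-s_r,\qquad qA_r\binom g2+qA'_r\binom{g'}2=e_r.
\end{equation}
First take the largest such $\nu_r$ with $A'_r\ge gt$. By \eqref{sig}, the sum $\sum_r(|H_r\setminus Z|-u-\nu_r)$ is a multiple of $M$. Decreasing $\nu_r$ by $M$ on a suitable number of the $q$ rows makes it a multiple of $q-1$. We then have
\[
gt\le A'_r=O(t),\qquad\nu_r\asymp b/q.
\]

Let $x_r\in\{0,\dots,q-2\}$ be the residue of $|H_r\setminus Z|-u-\nu_r$ modulo $q-1$. Since $q-1$ divides $\sum_rx_r$, we can add at most $q$ new ordinary columns having, in total, exactly $x_r$ units on row $r$ for each $r$.

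Define the \emph{pool} $W(\beta)$ of a site $\beta$ as follows. If $\beta$ lies on row $r$, include the points of $H_r\setminus Z$ that are not away at $\beta$. If $\beta$ lies on an ordinary column, include the $q-1$ points carried at $\beta$. These two sets are disjoint. Row $r$ has $u+\Delta(q-1)+x_r$ units, so at each of its sites
\begin{equation}\label{pool}
|W(\beta)|\equiv\nu_r\pmod{q-1},\qquad|W(\beta)|\sim\rho t.
\end{equation}

\medskip\noindent{\bf Step 6. Plain slots.}
For a site $\beta$ of row $r$, put $s(\beta)=\sum_L(\gamma(\beta,L)-1)$. Then $\sum_\beta s(\beta)=s_r$. We claim that there are positive integers $A(\beta)$ and $A'(\beta)=O(1)$, whose sums over the row are $A_r$ and $A'_r$, such that
\begin{equation}\label{local}
s(\beta)+gA(\beta)+g'A'(\beta)=\nu_r.
\end{equation}

Let $d=\gcd(g,g')$. Modulo $d$ we have $s(\beta)\equiv-D$ and $t\nu_r\equiv s_r\equiv-tD$, so $d$ divides $\nu_r-s(\beta)$. Choose $A'(\beta)\in[g]$ with $g'A'(\beta)\equiv\nu_r-s(\beta)\pmod g$. By \eqref{AA}, the number $A'_r-\sum_\beta A'(\beta)$ is a nonnegative multiple of $g/d$. Spread it as evenly as possible over the row in portions of size $g/d$. Now define $A(\beta)$ by \eqref{local}. As $s(\beta)=O(D)=o(\nu_r)$, we have $A(\beta)\sim\nu_r/g$, and the claim follows.

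At $\beta$, choose $A(\beta)+A'(\beta)=o(q)$ free directions other than the $D$ directions already in use. On each line of the first $A(\beta)$ directions create a \emph{plain slot} with $g$ vacancies and no guest. On each line of the other directions create one with $g'$ vacancies.

\medskip\noindent{\bf Step 7. Filling the slots.}
We treat one row $r$ at a time, and we omit the points of $Z$ from the parts. A point of $H_r\setminus Z$ is \emph{available} at a site of the row if it is not away there and is not yet in a cell there.

A \emph{batch} is a set of slots at distinct sites, to be filled with distinct points from a specified subset of one part $P$. This subset will always have at least $b/3$ points, and at least as many points as there are vacancies. We use the following batches, in the order listed.
\begin{itemize}
\item[(i)] For $y\in C$, the slots of $y$ given to $P$ form a batch. The subset consists of the points of $P$ not joined to $y$. By Step 4, all of them are used.
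\item[(ii)] For a substitute $z$, the slots of $z$ form a batch with $O(t/m)$ vacancies. The subset consists of the other points of its part that are not joined to $z$.
\item[(iii)] Put $n_0=M\lfloor b/(2g'M)\rfloor$. For each part, reserve $4g$ batches of $n_0$ plain slots of size $g'$. This is possible because every site has at least $q$ such slots. Every site has $O(q)$ of them, so the unreserved ones split into $O(q\lambda)$ batches with at most $b/2$ vacancies each. Fill these from the principal part.
\item[(iv)] Fill the reserved batches, using subsets specified below.
\end{itemize}

Each part has at most $w+mu+O(q\lambda)=o(b)$ batches. A batch joins a point to at most $g'$ others, except that a substitute gains $O(t/m)$ neighbours in its own batch. So at all times each point is joined to $o(b)$ points of its part. It therefore lies in $o(b)$ cells and is unavailable at $o(b)$ sites. At each site, only $O(Dq+u+q)=o(b)$ points are unavailable.

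We can thus fill each batch by Lemma \ref{swap}. The objects are the points of the subset, and the boxes are the slots. Joined points clash, and unavailable points are forbidden. Surplus points are accommodated in additional unrestricted boxes with one place each. Both rejection counts are $o(b)$, as required.

We now specify the subsets in (iv). Let $n'_P$ be the total number of plain slots of size $g'$ filled from $P$, including the reserved ones. Then
\begin{equation}\label{div}
e_P-n'_P\binom{g'}2\equiv0\pmod{\tbinom g2}.
\end{equation}
For nonprincipal parts this holds because $M$ divides both $e_P$ and $n'_P$. For the principal part it then follows from \eqref{AA}.

Let $\deg z$ be the degree of $z$ in the graph of unjoined pairs of $P$ just before (iv). Choose integers $0\le\mu_z\le4g$ with
\[
(g'-1)\mu_z\equiv\deg z\pmod{g-1},\qquad\sum_{z\in P}\mu_z=4gg'n_0.
\]
Such integers exist. The congruences determine each $\mu_z$ modulo $g-1$, and by \eqref{div} the required sum has the correct residue. Moreover, that sum is $\sim2gb$, while the attainable sums run from below $g|P|$ to above $3g|P|$ in steps of $g-1$.

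List each $z$ consecutively $\mu_z$ times, and deal the list cyclically into $4g$ sets. Each set has $g'n_0\sim b/2$ distinct points. These are the subsets for the reserved batches.

After (iv), the graph of unjoined pairs in $P$ has minimum degree $b-o(b)$. Its degrees are divisible by $g-1$, and by \eqref{div} its number of edges is divisible by $\binom g2$. Decompose it into copies of $K_g$ by Theorem \ref{dense}. By \eqref{AA}, the parts of row $r$ give exactly $qA_r\asymp\lambda b^2$ copies, which is the number of plain slots of size $g$ on the row.

Apply Lemma \ref{swap} once more, with these copies as objects, these slots as places, and the sites as boxes. Two copies clash if they intersect. A copy is forbidden at a site if one of its points is unavailable there.

Each point of a part lies in at most $b$ cells or copies. At any site, $O(q\nu_r+u+q)=O(b)$ points are away or in use, so the site rejects $O(b^2)=o(qA_r)$ copies. A copy is rejected by $O(b+t/m)=o(t)$ sites, and all sites have asymptotically equal numbers of places. Hence all the copies can be placed.

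Every slot is now a cell, and the cells at any one site are disjoint. Every pair of points of $E$ is joined exactly once. This is condition 2) of Proposition \ref{basic}.

\medskip\noindent{\bf Step 8. The attachments.}
At the sites of $\mathcal Z$, attach $Z$ by Proposition \ref{add}. At every other site $\beta$, use Proposition \ref{mult} with the cells just constructed and the following teams.
\begin{itemize}
\item Suppose that $\beta$ lies on row $r$. All vacancies at $\beta$ were filled from $W(\beta)$, and no guest at $\beta$ belongs to $W(\beta)$. For each direction $L$ in use, the $q$ cells of direction $L$ contain equally many points of the pool. Arrange these points into $L$-teams, assigning $V\setminus\ell$ to the points of the cell on $\ell$. By \eqref{local}, this uses $q\nu_r=O(b)$ points in all.
\item Divide the rest of the pool into full teams. On the chosen rows this is possible by \eqref{pool}. Elsewhere the pool has $0$ or $q-1$ points.
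\item If $\beta$ lies on the substitute column for $L$ and $x$, the $q$ points carried there form one more $L$-team. The point from row $r$ is assigned $V\setminus\ell(L,x+r)$.
\end{itemize}
The teams are disjoint. There are $O(t/q)$ of them and $kt/q=o(q)$, so Proposition \ref{mult} applies.

It remains to check condition 1) of Proposition \ref{basic}.
\begin{itemize}
\item A point of $Z$ receives $V$ along $\mathcal Z$.
\item A point of $H_r\setminus Z$ in no unit receives $V$ along row $r$.
\item A point $z_s$ of a unit on an ordinary column receives $V$ along its $s$th column arm and along all its row arms except the $s$th.
\item A substitute $z_s$ receives a line $\ell$ along its $s$th row arm, $V\setminus\ell$ along its $s$th column arm, and $V$ along its other row arms.
\item A point of $C_L$ with label $x$ receives $\ell(L,x+r)$ along row $r$, for every $r\in\F_q$. These $q$ lines partition $V$.
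\end{itemize}
Each $\pi_i$ is bijective on $\mathcal Z$ and on every row. Together with \eqref{arms}, this gives condition 1) in all five cases. Proposition \ref{basic} now yields a TD$(k,q^2t+ab+w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $k\asymp T^{1-2\vartheta-6\delta}/\log T$ and $n=T^{3-2\vartheta-6\delta}$. Taking $\delta$ small in terms of $\varepsilon$, we obtain from Theorem \ref{TD} that
\begin{equation}\label{general}
N(n)\ge k-2\ge n^{\frac{1-2\vartheta}{3-2\vartheta}-\varepsilon}
\end{equation}
for all large $n$. By Theorem \ref{short} we may take $\vartheta=1/20$, and under the Riemann hypothesis we may take $\vartheta=0$.
\end{proof}

\section{Applications}

\subsection{Latin squares of order $q(q+1)$}

The additive lift alone reaches the exponent $1/2$ along an explicit sequence of even orders.

\begin{Theorem}
For every odd prime $q$, we have $N(q(q+1))\ge q-1$.
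\end{Theorem}

\begin{proof}
Apply Proposition \ref{add} with $k=q+1$, $\sigma=1$ and $E=Z$. Adding a TD$(q+1,q)$ on $Z$ gives a TD$(q+1,q^2+q)$.
\end{proof}

\subsection{Mutually unbiased bases in square dimensions}

Wocjan and Beth \cite{wb} showed that $\mathbb C^{n^2}$ has at least $N(n)+2$ mutually unbiased bases. Theorem \ref{main} therefore has the following consequence.

\begin{Theorem}
For every $\varepsilon>0$ and every sufficiently large square $d$, the space $\mathbb C^d$ has at least $d^{9/58-\varepsilon}$ mutually unbiased bases.
\end{Theorem}

\section{Concluding remarks}

By \eqref{general}, any smaller short interval exponent improves Theorem \ref{main}. The construction needs both $q\ge k$ and $t\ge k$, so it cannot pass the exponent $1/3$. In particular, it does not decide whether $N(n)\gg n^{1/2}$. A natural next question is whether $1/3-\varepsilon$ can be reached without an unproved hypothesis on primes. We have made no attempt to estimate the order from which Theorem \ref{main} applies.

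\end{document}
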